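\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\newcommand{\bt}{\mathbf t}

\title[Weights and growth]{On the weights of the cohomology groups of local systems via growth of $L^2$-norms}
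\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth quasi-projective variety with a metric of Poincar\'e type and $\V$ a polarized variation of Hodge structure of weight $w$ over $X$. We prove that Saito's weight filtration on $H^i(X,\V)$ is a filtration by growth. A class has weight $w+i+k$ exactly when the least square integral of its representatives over the truncation $X_R$ has order of magnitude $R^k$. We also identify every term of the weight filtration of $Rj_*\V$ with a weighted $L^2$-complex. This extends the theorem of Zucker, Cattani-Kaplan-Schmid and Kashiwara-Kawai from the lowest weight to all weights. It applies in particular to locally symmetric varieties of any rank with arbitrary coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth quasi-projective variety $X$ of dimension $n$ and a polarized real variation of Hodge structure (VHS) $\V$ of weight $w$ over $X$. If $X$ is compact, harmonic forms describe the Hodge structure on $H^i(X,\V)$ completely. In general $H^i(X,\V)$ carries Saito's mixed Hodge structure (MHS), with weights $\geq w+i$ \cite{Sa}, and $L^2$-harmonic theory reaches only its lowest weight.

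For locally symmetric varieties the lowest weight is well understood. It is the image of the $L^2$-cohomology \cite{HZ}. The conjecture of Harris and Zucker, which compares the Hodge structures on $L^2$-cohomology and intersection cohomology, was proved for Hilbert modular varieties by M\"uller-Stach, Sheng, Ye and Zuo \cite{MSYZ} and in general by Looijenga \cite{Lo2}. Much less is known about the higher weights. In \cite{MSYZ} they are determined for Hilbert modular varieties by means of Eisenstein series. Ma \cite{Ma} determined them on $F^nH^n(X,\C)$ for all locally symmetric varieties. The problem of an analytic description of the whole weight filtration is raised in \cite{Cav} and \cite{Ma}. We give such a description in the present paper. It requires no homogeneity.

Let $j:X\hookrightarrow\bar X$ be a smooth projective compactification whose boundary $S=\bigcup S_a$ is a non-empty simple normal crossing divisor. As in \cite{MSYZ}, we assume that the local monodromies are unipotent. We give $X$ a complete K\"ahler metric of Poincar\'e type along $S$, and $\V$ its Hodge metric. Choose sections $\sigma_a$ defining the $S_a$, and hermitian metrics with $|\sigma_a|\leq e^{-1}$. Put
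$$
\rho=-\sum_a\log|\sigma_a|,\qquad X_R=\{\rho<R\}\subset X .
$$
Near $S$, the function $1/\rho$ is comparable to the length of the shortest loop around the boundary, so $X_R$ is a thick part of $X$. All forms are complex and locally square integrable, and $d$ is the differential of the flat connection, taken in the sense of distributions. Our point of departure is the following result.

\begin{theorem}[Zucker \cite{Zu1}, Cattani-Kaplan-Schmid \cite{CKS2}, Kashiwara-Kawai \cite{KK}]\label{pure}
The complex of sheaves of $\V$-valued $L^2$-forms on $\bar X$ is the intersection complex. In particular, $W_{w+i}H^i(X,\V)$ consists of the classes of closed square integrable forms.
\end{theorem}

For an integer $k\geq0$ we say that a form $\phi$ has \emph{order $\leq k$} if $\int_{X_R}|\phi|^2=O(R^k)$ as $R\to\infty$. For $\alpha\in H^i(X,\V)$ let $\|\alpha\|_R$ be the infimum of the $L^2$-norms of the closed forms on $X_R$ which represent $\alpha|_{X_R}$. For $\beta\in H^i_c(X,\V)$ let $\|\beta\|_{c,R}$ be the infimum of the $L^2$-norms of its representatives with compact support in $X_R$. The sign $\asymp$ means that the ratio of the two sides lies between two positive constants. Our main result is the following.

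\begin{theorem}\label{thm1}
Let $X$ and $\V$ be as above. Then:
\begin{itemize}
\item[(i)] For every $k\geq0$, the space $W_{w+i+k}H^i(X,\V)$ consists of the classes of closed forms of order $\leq k$.
\item[(ii)] Choose a linear splitting $H^i(X,\V)=\bigoplus_{k\geq0}H_k$ of the weight filtration, with $H_k\cong Gr^W_{w+i+k}$, and a norm on each $H_k$. Then, uniformly for $\alpha_k\in H_k$ and large $R$,
$$
\Big\|\sum_k\alpha_k\Big\|_R^2\asymp\sum_kR^k|\alpha_k|^2 .
$$
In particular, a non-zero class $\alpha$ lies in $W_{w+i+k}\setminus W_{w+i+k-1}$ if and only if $\|\alpha\|_R^2\asymp R^k$.
\item[(iii)] A non-zero class $\beta\in H^i_c(X,\V)$ lies in $W_{w+i-k}\setminus W_{w+i-k-1}$ if and only if $\|\beta\|_{c,R}^2\asymp R^{-k}$.
\end{itemize}
\end{theorem}

This is a global counterpart of Schmid's norm estimate \cite{Sch}, which reads off the weight filtration of a limit MHS from the growth of the Hodge norm. For constant coefficients the upper bounds are visible on logarithmic forms. For general $\V$ logarithmic representatives need not have the right growth, even when $k=0$.

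Behind Theorem \ref{thm1} lies a statement about sheaves. Let $\sW_0\subset\sW_1\subset\cdots$ be Saito's weight filtration of $Rj_*\V$, indexed so that $\sW_0$ is the intersection complex. For $t\in\R$ let $\sL_t$ be the complex of sheaves on $\bar X$ of forms $\phi$ such that $\rho^{-t}(|\phi|^2+|d\phi|^2)$ is integrable locally on $\bar X$.

\begin{theorem}\label{thm2}
Let $k\geq0$ be an integer and $k<t<k+1$. Then the natural map $\sL_t\to Rj_*\V$ identifies $\sL_t$ with $\sW_k$. Consequently the space of weighted harmonic $i$-forms
$$
\Big\{\phi\ \Big|\ \int_X\rho^{-t}|\phi|^2<\infty,\ d\phi=0,\ d^*(\rho^{-t}\phi)=0\Big\}
$$
is isomorphic to $H^i(\bar X,\sW_k)$ and maps onto $W_{w+i+k}H^i(X,\V)$.
\end{theorem}

The Hodge filtration can be read off from the same forms. Moreover, the degeneration of the weight spectral sequence becomes an estimate for primitives in which the loss of growth does not depend on $\V$.

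\begin{theorem}\label{thm3}
With the above notation:
\begin{itemize}
\item[(i)] The space $F^pH^i(X,\V)$ consists of the classes of closed forms of finite order whose $(a,b)$-component has values in $F^{p-a}$ for all $a,b$.
\item[(ii)] A form of order $\leq k$ which is exact on $X$ has a primitive of order $\leq k+1$.
\end{itemize}
\end{theorem}

Thus Saito's MHS is the cohomology of the complex of forms of finite order, filtered by order and by type.

On the last Hodge subspace no infimum is needed. Let $F^{p_0}$ be the last non-zero Hodge bundle of $\V$ and $\bar F^{p_0}$ its canonical extension. Then
$$
F^{n+p_0}H^n(X,\V)=H^0(\bar X,\Omega^n_{\bar X}(\log S)\otimes\bar F^{p_0}).
$$

\begin{theorem}\label{thm4}
Let $f\neq0$ lie in this space and put $k=\inf\{t\geq0\mid\int_X\rho^{-t}|f|^2<\infty\}$. Then $k$ is an integer, and $f$ lies in $W_{w+n+k}\setminus W_{w+n+k-1}$.
\end{theorem}

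These theorems apply to every neat arithmetic quotient of a Hermitian symmetric domain, with a smooth projective toroidal compactification having simple normal crossing boundary and any locally homogeneous real VHS. The integral in Theorem \ref{thm4} is independent of the K\"ahler metric. In the locally symmetric case $f$ is a holomorphic modular form, and its Hodge theoretic weight is given by the abscissa of convergence of its weighted Petersson integral.

Let us describe the closest earlier work. On locally symmetric spaces with the \emph{invariant} metric, Franke's weighted $L^2$-cohomology \cite{Fr} was identified by Nair \cite{Na1} with the weighted cohomology of \cite{GHM}. The latter corresponds to Morel's truncations \cite{Mo} on the Baily-Borel compactification, see \cite{Na2} and \cite{Ni}. There $Rj_*\V$ is in general not perverse, and these truncations do not give the weight filtration on cohomology. In the proof of Theorem \ref{thm2} we borrow three ideas: Morel's description of truncations by stalks and costalks, the local Hecke operator of Looijenga \cite{Lo1} and Looijenga-Rapoport \cite{LR}, and Zucker's homotopy operators \cite{Zu2}. Theorem \ref{thm2} yields the exponents in Theorem \ref{thm1} only up to an arbitrarily small error. To remove the error we separate the critical exponents of the different boundary strata by means of the decomposition of $\sW_k/\sW_{k-1}$ by supports. Theorem \ref{thm3} (i) is a variant of the Dolbeault lemma with logarithmic growth \cite{HP}. Theorem \ref{thm4} is related to the known link between weights on the lowest Hodge piece and poles of archimedean zeta functions \cite{DLY}.

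Two points are left open. Except in Theorem \ref{thm4}, we do not prove that optimal representatives on a locally symmetric variety can be chosen to be automorphic forms. Nor do we prove that one representative can be optimal for $W$ and $F$ at the same time.

Section \ref{prel} recalls the norm estimates and the facts on mixed Hodge modules that we use. In Section \ref{local} we determine the local cohomology of the weight filtration as a sum of eigenspaces. Section \ref{weighted} does the same for the weighted $L^2$-complexes and compares the two. Section \ref{critical} treats the critical exponents. The theorems stated above are proved in the last section.

\section{Preliminaries and Saito's weight filtration}\label{prel}

A \emph{chart} is a small open set $U=\Delta^r\times\Delta^{n-r}\subset\bar X$, with $\Delta$ the unit disc and coordinates $(z_1,\ldots,z_r,z')$, in which $S=\{z_1\cdots z_r=0\}$. Write $z_j=\exp(2\pi\sqrt{-1}(x_j+\sqrt{-1}y_j))$. That the metric is of Poincar\'e type means that over compact subsets of $U$ it is quasi-isometric to
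$$
\sum_{j\leq r}y_j^{-2}(dx_j^2+dy_j^2)+|dz'|^2 .
$$
Smooth functions on $\bar X$ have bounded differential, and so does $\log\rho$.

Let $V$ be the space of multivalued flat complex sections of $\V$ on $U\cap X$. Let $N_1,\ldots,N_r$ be the monodromy logarithms, with signs such that
$$
\hat v=\exp\Big(\sum x_jN_j\Big)v,\qquad
\tilde v=\exp\Big(\sum(x_j+\sqrt{-1}y_j)N_j\Big)v
$$
are single valued for $v\in V$. The $\tilde v$ trivialize the canonical extension $\bar\sV$. In the frame $\hat v$ we have
$$
d=d_0+\sum_j dx_j\wedge N_j,
$$
where $d_0$ differentiates the coefficients.

We identify $V$ with the fibre of $\bar\sV$ at the centre of $U$. It carries the limit MHS, whose weight filtration is the monodromy filtration $W(N_1+\cdots+N_r)$ shifted by $w$, and for which each $N_j$ has type $(-1,-1)$ \cite{Sch,CK}. Let $Y$ act by $p+q-w$ on Deligne's subspace $I^{p,q}$. Then $Y$ preserves every sub-MHS, and $[Y,N_j]=-2N_j$.

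Choose an ordering of $z_1,\ldots,z_r$, which we write as the natural one. For $1\leq a\leq r$ put
$$
W^a=W(N_1+\cdots+N_a),\qquad s_a=\log(y_a/y_{a+1}),\qquad y_{r+1}=1 .
$$
The filtrations $W^a$ are centred at $0$. A \emph{sector} is a region on which each $s_a$ is bounded below and $z'$ stays in a compact set.

\begin{theorem}[\cite{CKS1} Theorem 5.21, \cite{Ka1} \S3.4]\label{norm}
There is a basis $\{v\}$ of $V$ which is adapted to all of $W^1,\ldots,W^r$. Let $e_a(v)$ be the degree of $v$ for $W^a$. On every sector, for bounded $x$,
$$
\Big|\sum_vc_vv\Big|^2\asymp\sum_v|c_v|^2\exp\Big(\sum_ae_a(v)s_a\Big).
$$
\end{theorem}

It follows that an endomorphism preserving all $W^a$ is bounded on sectors, and that the estimate holds for every adapted basis. The map $N_j$ preserves all $W^a$ and lowers $W^a$ by $2$ for $a\geq j$. Hence $y_jN_j$ and $dx_j\wedge N_j$ are bounded operators, and the estimate holds also for the frames $\hat v$ and $\tilde v$. Since $Y$ preserves all $W^a$ and splits $W^r$, we may replace each $v$ by its component of $Y$-degree $e_r(v)$. So we assume $Yv=e_r(v)v$.

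We shall need a separate exponent for each codimension. At a point of $X$ let $\lambda_1\geq\cdots\geq\lambda_n$ be the $n$ largest of the numbers $-\log|\sigma_a|$, completed by $1$'s if necessary, and put $\lambda_{n+1}=1$. For $\bt=(t_1,\ldots,t_n)\in\R^n$ put
$$
\rho_\bt=\prod_{c=1}^n(\lambda_c/\lambda_{c+1})^{t_c}.
$$
Let $\sL_\bt$ be the complex of sheaves on $\bar X$ of forms $\phi$ such that $\rho_\bt^{-1}(|\phi|^2+|d\phi|^2)$ is locally integrable. Let $L_\bt$ be the complex of its global sections. The sheaves are modules over $C^\infty_{\bar X}$, so $L_\bt$ computes their hypercohomology. They increase with each $t_c$. For $\bt=(t,\ldots,t)$ we have $\rho_\bt\asymp\rho^t$, and we recover $\sL_t$, with global sections $L_t$.

In a chart write $\phi=\sum f_{I,v}\wedge dx_I\otimes\hat v$, where $I\subset\{1,\ldots,r\}$ and $f_{I,v}$ involves only $ds_a,dz',d\bar z'$. Put
$$
m_a(I,v)=2\,|I\cap\{1,\ldots,a\}|+e_a(v).
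$$
We have $|dx_j|\asymp y_j$, and the volume form is comparable to $\prod_j y_j^{-1}$ times the Lebesgue measure $d\mu$ in $(x,s,z')$. So on a sector
\begin{equation}\label{density}
\rho_\bt^{-1}|\phi|^2\,d\mathrm{vol}\ \asymp\
\sum_{I,v}|f_{I,v}|^2\exp\Big(\sum_{a=1}^r\big(m_a(I,v)-a-t_a\big)s_a\Big)\,d\mu ,
\end{equation}
where $|f_{I,v}|$ is the Euclidean norm.

Now we recall the results of Saito \cite{Sa}; see also \cite{Ka2} and \cite{EZ}. We call a complex $\sK$ on $\bar X$ perverse if $\sK[n]$ is a perverse sheaf. The complex $\sM=Rj_*\V$ is perverse, and $\sM[n]$ underlies a mixed Hodge module. Let $\sW_k\subset\sM$ correspond to its part of weight $\leq w+n+k$. Then $\sW_{-1}=0$, and $\sW_0$ is the intersection complex. The group $H^i(\bar X,\sW_k/\sW_{k-1})$ is pure of weight $w+i+k$, and
\begin{equation}\label{defW}
W_{w+i+k}H^i(X,\V)=\mathrm{Im}\big(H^i(\bar X,\sW_k)\to H^i(X,\V)\big).
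\end{equation}
For $k\geq1$ the decomposition by strict supports reads
\begin{equation}\label{supports}
\sW_k/\sW_{k-1}=\sG_k^1\oplus\cdots\oplus\sG_k^n ,
\end{equation}
where $\sG_k^c$ is a sum of intersection complexes on closures of strata of codimension $c$. We also put $\sG_0^0=\sW_0$.

For $k\geq1$ and $C\subset\{1,\ldots,n\}$ let $\sW_{k,C}$ be the preimage in $\sW_k$ of $\bigoplus_{c\in C}\sG_k^c$. It underlies a mixed Hodge submodule. It is $\sW_{k-1}$ for $C=\emptyset$ and $\sW_k$ for $C=\{1,\ldots,n\}$. We put
$$
k_c=k\quad(c\in C),\qquad k_c=k-1\quad(c\notin C).
$$

\section{Local cohomology of the weight filtration}\label{local}

Fix $\sP=\sW_{k,C}$ and a chart $U$ with $r\geq1$. Put $Z=\{z_1=\cdots=z_r=0\}$ and $U^\circ=U\setminus Z$.

The complex $\sP$ is the de Rham complex of a $\mathcal D$-submodule $M\subset\bar\sV(*S)$. We use the standard description of such modules, see \cite{GGM} and \cite{Sa} \S3. There are subspaces $V_I\subset V$ for $I\subset\{1,\ldots,r\}$, with
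$$
N_jV_I\subset V_{I\cup\{j\}}\subset V_I,
$$
such that $M|_U$ is generated over $\sO_U$ by the sections $z^\nu\tilde v$ with $\nu\in\Z^r$ and $v\in V_{\{j\,:\,\nu_j<0\}}$. The Tate twist $V_I(-|I|)$ is obtained from $M$ by taking vanishing cycles along $z_j$ for $j\in I$ and nearby cycles along the other $z_j$. So $V_I$ is a sub-MHS of $V$, and it is stable under $Y$.

Let $o$ be the inclusion of the origin in the transversal slice $\Delta^r\times\{0\}$. The stalk $o^*\sP$ and the costalk $o^!\sP$ of the restriction to this slice are represented by the complexes of MHS
$$
A^q=\bigoplus_{|I|=q}V_I(-q),\qquad B^q=\bigoplus_{|I|=2r-q}V_I(-r).
$$
Up to signs and constants, their differentials are given by the $N_j$ and by the inclusions respectively. These are the iterated cones of the maps can and Var (\cite{Sa} 2.24).

\begin{lemma}\label{bounds}
The weights of $H^*(A)$ are $\leq w+r+k_r$. The weights of $H^*(B)$ are $>w+r+k_r$.
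\end{lemma}

\begin{proof}
On the slice, $\sG_l^c$ is a pure complex of weight $w+l$, and it is zero for $c>r$. Hence $H^q(o^*\sG_l^c)$ has weights $\leq w+l+q$, and $H^q(o^!\sG_l^c)$ has weights $\geq w+l+q$ (\cite{Sa} 2.26). If $c=r$, both groups vanish unless $q=r$. If $c<r$, the support conditions for an intersection complex show that the first vanishes unless $q\leq r-1$ and the second vanishes unless $q\geq r+1$.

Now $\sP$ is an iterated extension of complexes $\sG_l^c$ with $l\leq k$, and with $l\leq k_r$ if $c=r$. Since $k-1\leq k_r$, this proves the first assertion. Further $o^!\sM=0$, so $o^!\sP=o^!(\sM/\sP)[-1]$. The quotient $\sM/\sP$ is an iterated extension of complexes $\sG_l^c$ with $l\geq k$, and with $l>k_r$ if $c=r$. Since $k\geq k_r$, this proves the second assertion.
\end{proof}

To compare these weights with growth, we realize them as eigenvalues. Let $\Phi:U\to U$ be the finite map $(z_1,\ldots,z_r,z')\mapsto(z_1^2,\ldots,z_r^2,z')$. For a scalar form $f$ and $v\in V$ with $Yv=ev$, define
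$$
\Phi^*(f\otimes\hat v)=2^{e/2}\,\Phi^*f\otimes\hat v .
$$
Since $\Phi^*dx_j=2dx_j$ and $N_j$ lowers $e$ by $2$, this operator commutes with $d$. So it defines a morphism $\sM\to\Phi_*\sM$ on $U$. For the same reason $\Phi^*\tilde v=2^{e/2}\tilde v$.

Whether a form $z^\nu\frac{dz_I}{z_I}\otimes\tilde v$ belongs to the de Rham complex of $M$ depends on $\nu$ only through the signs of the $\nu_j$. As the $V_I$ are stable under $Y$, the operator $\Phi^*$ preserves this complex. So it also defines a morphism $\sP\to\Phi_*\sP$.

\begin{proposition}\label{stalkP}
The restriction $H^*(U,\sP)\to H^*(U^\circ,\sP)$ is injective. Its image is the sum of the generalized eigenspaces of $\Phi^*$ for the eigenvalues $2^{m/2}$ with $m\leq r+k_r$.
\end{proposition}

\begin{proof}
For $J\subset\{1,\ldots,r\}$ let $U_J=\{z_j\neq0\text{ for }j\in J\}$. Let $A_J$ be the complex spanned by the forms $\frac{dz_I}{z_I}\otimes\tilde v$ with $v\in V_{I\setminus J}$. It consists of sections over $U_J$ of the de Rham complex of $M$, and it computes $H^*(U_J,\sP)$. Indeed, by constructibility we may replace $U_J$ by a product of closed discs and annuli, on which the terms of the de Rham complex are acyclic. The Poincar\'e lemma removes the variables $z'$. The Lie derivative along $z_j\partial/\partial z_j$ is homotopic to zero and is invertible on the Laurent series with no term $\nu_j=0$. What remains is $A_J$.

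We have $A_\emptyset=A$. The sets $U_{\{j\}}$ cover $U^\circ$, so $H^*_Z(U,\sP)$ is computed by the total complex of the cube $(A_J)_J$. For fixed $I\neq\{1,\ldots,r\}$, the cube $(V_{I\setminus J})_J$ is constant in each direction $j\notin I$ and hence acyclic. Therefore the total complex is quasi-isomorphic to its subcomplex with $I=\{1,\ldots,r\}$, which is $B$.

On $\frac{dz_I}{z_I}\otimes\tilde v$ with $Yv=ev$, the operator $\Phi^*$ acts by $2^{m/2}$ with $m=2|I|+e$. On $A$ and $B$ the number $w+m$ is Deligne's grading of the weight filtration. By Lemma \ref{bounds}, only $m\leq r+k_r$ occurs in $H^*(U,\sP)$, and only $m>r+k_r$ occurs in $H^*_Z(U,\sP)$. The long exact sequence of local cohomology gives the assertion.
\end{proof}

\section{Weighted $L^2$-cohomology and the weight filtration}\label{weighted}

We use two homotopies. Call a form in a chart \emph{invariant} if its coefficients $f_{I,v}$ do not depend on $x$. Let $\mathrm{Av}$ be the operator which averages the coefficients over $x\in(\R/\Z)^r$.

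\begin{lemma}\label{average}
There is an operator $K$ with $dK+Kd=1-\mathrm{Av}$, such that $K$ and $\mathrm{Av}$ act along the tori $\{y,z'\text{ constant}\}$ and are bounded for the $L^2$-norms on these tori, uniformly on sectors.
\end{lemma}

\begin{proof}
Let $\mathrm{Av}_j$ be the average over $x_j$, let $\partial_j$ be the derivative of the coefficients in $x_j$, and let $\iota_j$ be the contraction with $\partial/\partial x_j$. Then $d\iota_j+\iota_jd=\partial_j+N_j$. On functions of mean zero $\partial_j$ has a bounded inverse, and $N_j$ is bounded and nilpotent. So
$$
G_j=\sum_{l\geq0}(-N_j)^l\partial_j^{-l-1}(1-\mathrm{Av}_j)
$$
is bounded, because the density \eqref{density} is independent of $x$. It commutes with $d$. Hence $K_j=\iota_jG_j$ is bounded and satisfies $dK_j+K_jd=1-\mathrm{Av}_j$. Take $K=\sum_j\mathrm{Av}_1\cdots\mathrm{Av}_{j-1}K_j$.
\end{proof}

Let $\gamma\neq0$ be real, and let $\theta$ be a smooth function on $(b,\infty)$ with compact support and integral $1$. Define
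$$
\sI f(s)=-\int_s^\infty f\quad(\gamma>0),\qquad
\sI f(s)=\int\theta(\tau)\Big(\int_\tau^sf\Big)d\tau\quad(\gamma<0).
$$
Consider forms $f=f_0+ds\wedge f_1$ on a cylinder $(b,\infty)\times T$, with a differential $d=ds\wedge\partial_s+d_T$, where $d_T$ does not depend on $s$. Put $Hf=\sI f_1$. Put $Pf=0$ if $\gamma>0$, and $Pf=\int\theta(\tau)f_0(\tau)\,d\tau$ if $\gamma<0$. The next lemma is well known, compare \cite{Zu2} \S2.

\begin{lemma}\label{hardy}
Let $\|\cdot\|_T$ be a weighted $L^2$-norm on $T$. The operators $\sI$, $H$ and $P$ are bounded for the norm with square $\int(\|f_0\|_T^2+\|f_1\|_T^2)e^{\gamma s}ds$. If $f$ and $df$ have finite norm, then $dHf+Hdf=f-Pf$.
\end{lemma}

\begin{proof}
After conjugation by $e^{\gamma s/2}$, the integral kernel of $\sI$ is $O(e^{-|\gamma||s-s'|/2})$. So $\sI$ is bounded by Young's inequality. The operator $P$ is bounded because constants have finite norm when $\gamma<0$. After pairing with a test form on $T$, the homotopy formula reduces to $\sI\partial_sf_0=f_0-Pf$. This is clear for $\gamma<0$. For $\gamma>0$ it holds because a function which lies in $L^2(e^{\gamma s}ds)$ together with its derivative tends to $0$.
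\end{proof}

The map $\Phi$ shifts $s_r$ by $\log2$ and fixes the other $s_a$. By \eqref{density}, $\Phi^*$ defines a morphism $\sL_\bt\to\Phi_*\sL_\bt$ on $U$.

\begin{proposition}\label{stalkL}
Let $U$ be a chart with $r\geq1$ and assume $t_r\notin\Z$. Then $\Phi^*$ is diagonalizable on $H^*(U^\circ,\sL_\bt)$, with eigenvalues of the form $2^{m/2}$, $m\in\Z$. The restriction $H^*(U,\sL_\bt)\to H^*(U^\circ,\sL_\bt)$ is injective, and its image is the sum of the eigenspaces with $m<r+t_r$.
\end{proposition}

\begin{proof}
By Lemma \ref{average} we may use invariant forms. Give $f\wedge dx_I\otimes\hat v$, with $Yv=ev$, the degree $m=2|I|+e$. This grading commutes with $d$. On every sector it is the grading by $m_r(I,v)$, so its projections are bounded. Thus both complexes of invariant forms are direct sums over $m$, and we fix $m$.

Put $s=-\log\sum_jy_j^{-1}$. The flow $g_\tau:y\mapsto e^\tau y$ identifies $U\cap X$ with a cylinder $\R\times T$ with coordinate $s$. Both $\partial_s=\sum y_j\partial/\partial y_j$ and $ds$ are bounded. Sections over $U$ are required to be square integrable on the sets $\{s\geq b\}$, and sections over $U^\circ$ on the sets $\{b\leq s\leq b'\}$, in both cases with $z'$ in a compact set. The flow shifts $s_r$ and fixes the other $s_a$. So by \eqref{density} the norm is equivalent to one of the kind considered in Lemma \ref{hardy}, with
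$$
\gamma=m-r-t_r\neq0 .
$$
If $\gamma>0$, the complex over $U$ is acyclic. If $\gamma<0$, the operators $H$ and $P$ act on both complexes, and $P$ maps sections over $U^\circ$ to sections over $U$. In this case the restriction is a homotopy equivalence.

Finally, on invariant forms of degree $m$ we have $\Phi^*=2^{m/2}g_{\log2}^*$. The operator $\int_0^{\log2}g_\tau^*\iota_{\partial_s}\,d\tau$ is a homotopy between $g^*_{\log2}$ and the identity.
\end{proof}

The forms on $X$ which are locally square integrable together with their differential give a fine resolution of $\V$. This provides the natural map $\sL_\bt\to\sM$.

\begin{theorem}\label{comparison}
Let $k\geq1$ and $C\subset\{1,\ldots,n\}$. Assume $k_c<t_c<k_c+1$ for all $c$. Then $\sL_\bt$ is perverse, and $\sL_\bt\to\sM$ is a monomorphism with image $\sW_{k,C}$.
\end{theorem}

\begin{proof}
Write $\sL=\sL_\bt$ and $\sP=\sW_{k,C}$. The assertion is local on $\bar X$, and it holds on $X$. We use induction on the codimension $r$ of the stratum. So let $U$ be a chart and assume the assertion on $U^\circ$.

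There is then a unique isomorphism $\sP|_{U^\circ}\cong\sL|_{U^\circ}$ compatible with the maps to $\sM$. It commutes with $\Phi^*$. Indeed, $\Phi_*\sL\to\Phi_*\sM$ is a monomorphism on $U^\circ$ because $\Phi$ is finite, and the two resulting maps $\sP\to\Phi_*\sL$ agree after composition with it.

Let $\kappa:U^\circ\to U$ be the inclusion and put $\sK=R\kappa_*\kappa^*\sP=R\kappa_*\kappa^*\sL$. For an integer $m$, the conditions $m\leq r+k_r$ and $m<r+t_r$ are equivalent. Apply Propositions \ref{stalkP} and \ref{stalkL} to arbitrarily small charts centred at points of $Z$. They show that the maps $\sP\to\sK$ and $\sL\to\sK$ are injective on cohomology sheaves and have the same image there.

The cone $\sQ$ of $\sL\to\sK$ is therefore supported on $Z$ and has constant cohomology sheaves. The composite $\sP\to\sK\to\sQ$ is zero on cohomology sheaves. It corresponds to a morphism $\sP|_Z\to\sQ|_Z$ between complexes with constant cohomology on the contractible manifold $Z$. Such complexes form a category equivalent to the derived category of vector spaces, so the morphism is zero. Hence $\sP\to\sK$ lifts to a map $\sP\to\sL$, which is an isomorphism on cohomology sheaves. It is compatible with the maps to $\sM=Rj_*\V$, because a map to $\sM$ is determined by its restriction to $X$.
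\end{proof}

\begin{corollary}\label{duality}
For $\bt$ as in Theorem \ref{comparison}, integration over $X$ gives a perfect pairing of finite dimensional spaces
$$
H^i(L_\bt(\V))\times H^{2n-i}(L_{-\bt}(\V^*))\to\C ,
$$
and $d$ has closed range in both complexes.
\end{corollary}

\begin{proof}
The underlying weighted $L^2$-spaces are dual to each other. Since $X$ is complete, smooth forms with compact support are dense in the graph norms. So the two differentials are transposes of each other up to sign. The cohomology of $L_\bt(\V)$ is finite dimensional by Theorem \ref{comparison}. Hence its differential has closed range, and so does the transpose. The assertion follows.
\end{proof}

\section{The critical exponents}\label{critical}

At an integer $t=k$, several exponents in \eqref{density} can vanish at the same time. This could produce powers of $\log R$ in the growth of a class. We first treat one codimension at a time and then use \eqref{supports}.

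For $k\in\Z$ and $C\subset\{1,\ldots,n\}$, write $\sL_{k,C}$ and $L_{k,C}$ for the complexes with $t_c=k+\frac12$ for $c\in C$ and $t_c=k-\frac12$ for $c\notin C$. Let $B_k$ be the space of forms $\phi$ with
$$
\sup_{R\geq1}\ R^{-k}\int_{R\leq\rho\leq2R}|\phi|^2<\infty .
$$
This condition does not change when $\rho$ is replaced by a comparable function. The space $B_k$ contains all forms with $\int\rho^{-k+1/2}|\phi|^2<\infty$. For $k\geq1$ its elements have order $\leq k$.

\begin{proposition}\label{regularity}
Let $k\in\Z$ and $1\leq c\leq n$. If $\phi\in L_{k,\{c\}}$ and $d\phi\in L_{k-1/2}$, then there is $\eta\in L_{k,\{c\}}$ with $\phi-d\eta\in B_k$.
\end{proposition}

\begin{proof}
Put $\sL^+=\sL_{k,\{c\}}$ and $\sL^-=\sL_{k-1/2}$. Let $L^2_+$ and $L^2_-$ denote the corresponding integrability conditions on a form alone, with no condition on its differential. Put $\delta=\lambda_{c+1}/\lambda_c$. The two weights differ by the factor $\delta$. Thus $\delta L^2_+\subset L^2_-$, and the two conditions agree on any set where $\delta$ is bounded below. The proof has three steps.

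{\bf Step 1}: An auxiliary complex. In a chart with $r\geq c$, let $\xi$ be the bounded measurable vector field $\sum_{j\in J}y_j\partial/\partial y_j$, where $J$ is the set of indices of the $c$ largest $y_j$. In a chart with $r<c$ put $\xi=0$. For a smooth function $h$ on $\bar X$ we have $\xi h=O(1/\lambda_c)$, because $\partial h/\partial y_j=O(|z_j|)$.

The fields $\xi$ of two charts differ by $O(\delta)$. This is clear where $\delta$ is bounded below. Where $\delta$ is small, the two sets $J$ correspond to the same components of $S$. The coordinates $x_j,y_j$ attached to a component change by smooth functions on $\bar X$, and $|\partial/\partial y_j|\asymp1/y_j$. So the difference there is $O(1/\lambda_c)$.

Hence, for a form $\psi$ in $L^2_+$, the local condition
\begin{equation}\label{E}
\psi\in B_k,\qquad\iota_\xi\psi\in L^2_-
\end{equation}
does not depend on the chart. Let $\sE\subset\sL^+$ be the subcomplex of sections $\phi$ such that $\phi$ and $d\phi$ satisfy \eqref{E} locally on $\bar X$. It contains $\sL^-$. Its terms are modules over $C^\infty_{\bar X}$, since $\iota_\xi(dh\wedge\phi)=(\xi h)\phi-dh\wedge\iota_\xi\phi$.

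It suffices to prove that $\sL^+/\sE$ is exact. For then, all sheaves being fine, $\Gamma(\bar X,\sL^+)/\Gamma(\bar X,\sE)$ is exact, and this implies the proposition.

So let $\phi$ be a germ of $\sL^+$ at the centre of a chart, with $d\phi\in\sE$. We must find a germ $\eta$ of $\sL^+$ with $\phi-d\eta\in\sE$. We may assume $r\geq c$, since otherwise $\sL^+=\sL^-$ there. The operators $\mathrm{Av}$ and $K$ of Lemma \ref{average} preserve $L^2_\pm$ and $B_k$, and they commute with $\iota_\xi$ up to sign. Hence they preserve $\sE$. Since $\phi=\mathrm{Av}\,\phi+dK\phi+Kd\phi$, we may assume that $\phi$ is invariant.

{\bf Step 2}: Removal of the radial component. For each ordering $\pi$ of the variables consider the sector
$$
\Sigma_\pi=\{s_a>-1\text{ for }a<r,\ s_r>b\},
$$
with $b$ large and $z'$ small. As $d-d_0$ is bounded, both $f_{I,v}$ and $d_0f_{I,v}$ are square integrable on $\Sigma_\pi$ for the weight in \eqref{density}. Apply Lemma \ref{hardy} to each $f_{I,v}$, with the differential $d_0$, the variable $s_c$ and the exponent
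$$
\gamma=m_c(I,v)-c-k-\tfrac12\neq0 .
$$
We obtain an invariant form $\eta_\pi=\sum Hf_{I,v}\wedge dx_I\otimes\hat v$. It lies in $L^2_+$ on $\Sigma_\pi$ together with $d\eta_\pi$. If $\iota$ denotes contraction with $\partial/\partial s_c$, then
$$
\iota\eta_\pi=0,\qquad\iota\,d\eta_\pi=\iota\phi .
$$
On the part of $\Sigma_\pi$ where $\delta$ is small, the first $c$ variables are the $c$ largest ones. So there $s_c$ is large and $\partial/\partial s_c=\xi$.

Choose a smooth function $\chi\geq0$ with support in $(-1,\infty)$ and equal to $1$ on $[0,\infty)$. Normalize the functions $\prod_{a<r}\chi(s_a)$, one for each $\pi$, to a partition of unity $\chi_\pi$. Then $d\chi_\pi$ is bounded, and $\xi\chi_\pi=0$ where $\delta$ is small. So $\eta=\sum\chi_\pi\eta_\pi$ is a germ of $\sL^+$, and $\phi'=\phi-d\eta$ satisfies $\iota_\xi\phi'=0$ where $\delta$ is small. In particular $\iota_\xi\phi'\in L^2_-$. As $d\phi'=d\phi$, it remains to show that $\phi'\in B_k$.

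{\bf Step 3}: The estimate. It suffices to work on a sector $\{s_a\geq0\}$ on which $s=s_c$ and $s_r$ are large. Regard a coefficient $f=f_{I,v}$ of $\phi'$ as a function of $s$ with values in the weighted $L^2$-space $\sH$ of the other variables. This space is the same for $L^2_+$ and $L^2_-$. Put $l=m_c(I,v)-c-k\in\Z$. Since $\iota_\xi\phi'=0$, the derivative $\partial_sf$ is the corresponding coefficient of $\iota_\xi d\phi$. Therefore
$$
f\in L^2(e^{(l-1/2)s}ds;\sH),\qquad\partial_sf\in L^2(e^{(l+1/2)s}ds;\sH).
$$
Take the operator $\sI$ for $\gamma=l+\frac12$. Then $f=\sI\partial_sf+f_\infty$ with a constant $f_\infty\in\sH$, and the first summand gives a form in $L^2_-$.

If $l<0$, the constant also gives a form in $L^2_-$. If $l>0$, the constant is zero, because it lies in $L^2(e^{(l-1/2)s}ds;\sH)$. Let $l=0$. Then the density \eqref{density} for the weight $\rho^{-k}$ does not depend on $s$, and it is bounded by the density which defines $\sH$. For fixed values of the other variables, the condition $R\leq\rho\leq2R$ confines $s$ to an interval of bounded length. So the contribution of $f_\infty$ to $\int_{R\leq\rho\leq2R}\rho^{-k}|\phi'|^2$ is $O(\|f_\infty\|_\sH^2)$, uniformly in $R$. This proves $\phi'\in B_k$.
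\end{proof}

\begin{corollary}\label{allc}
Let $k\geq1$. If $\phi\in L_{k+1/2}$ and $d\phi\in L_{k-1/2}$, then there is $\eta\in L_{k+1/2}$ such that $\phi-d\eta$ has order $\leq k$.
\end{corollary}

\begin{proof}
By Theorem \ref{comparison} and \eqref{supports}, the map
$$
\bigoplus_{c=1}^nL_{k,\{c\}}/L_{k-1/2}\longrightarrow L_{k+1/2}/L_{k-1/2}
$$
is a quasi-isomorphism. So modulo $dL_{k+1/2}$ the form $\phi$ is the sum of an element of $L_{k-1/2}$ and of forms $\phi_c\in L_{k,\{c\}}$ with $d\phi_c\in L_{k-1/2}$. Apply Proposition \ref{regularity} to each $\phi_c$.
\end{proof}

\begin{corollary}\label{compact}
Let $k\geq0$ and let $\beta\in H_c^{2n-i}(X,\V^*)$ annihilate $W_{w+i+k-1}H^i(X,\V)$. Then $\|\beta\|^2_{c,R}=O(R^{-k})$.
\end{corollary}

\begin{proof}
Let $\omega$ be a smooth representative of $\beta$ with compact support. This settles the case $k=0$, so let $k\geq1$. For each $c$ let $E_c\subset H^i(L_{k+1/2})$ be the image of $H^i(L_{k,C})$, where $C$ is the complement of $\{c\}$. By Theorem \ref{comparison}, $E_c$ is the kernel of
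$$
H^i(\bar X,\sW_k)\to H^i(\bar X,\sG_k^c).
$$
So $\bigcap_cE_c$ is the image of $H^i(\bar X,\sW_{k-1})$, on which $\beta$ vanishes. As a linear form on $H^i(L_{k+1/2})$, the class $\beta$ is therefore a sum of linear forms $\beta_c$ with $\beta_c|_{E_c}=0$.

By Corollary \ref{duality}, $\beta_c$ is given by a closed form in $L_{-k-1/2}(\V^*)$ which can be written as $d\psi_c$ with $\psi_c\in L_{-k,\{c\}}(\V^*)$. By Proposition \ref{regularity}, applied to $\V^*$ and $-k$, we may take $\psi_c\in B_{-k}$. By Corollary \ref{duality} again, $\omega-\sum d\psi_c$ is exact in $L_{-k-1/2}(\V^*)$. Hence $\omega=d\psi$ with $\psi\in B_{-k}$.

Let $\chi_R=\chi(\rho/R)$, where $\chi$ is smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Then $|d\chi_R|$ is bounded independently of $R$. For large $R$ the class $\beta$ is represented by
$$
\omega-d(\chi_R\psi)=-d\chi_R\wedge\psi .
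$$
This form has support in $\{R/4\leq\rho\leq R/2\}$, and its square integral is $O(R^{-k})$.
\end{proof}

\section{The mixed Hodge structure and the growth of cohomology classes}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first assertion is Theorem \ref{comparison} for $\sW_{k+1,\emptyset}=\sW_k$. By Corollary \ref{duality}, $d$ has closed range in $L_t$. So every class of $H^i(L_t)$ has a unique representative which is orthogonal to the exact forms. Since forms with compact support are dense in the graph norm, this orthogonality means $d^*(\rho^{-t}\phi)=0$. The last assertion follows from \eqref{defW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A closed form of order $\leq k$ lies in $L_{k+1/2}$, so its class lies in $W_{w+i+k}$ by Theorem \ref{thm2}. Conversely, a class in $W_{w+i+k}$ is represented by a closed form in $L_{k+1/2}$. For $k\geq1$, Corollary \ref{allc} replaces this form by one of order $\leq k$. For $k=0$ we use Theorem \ref{pure}. This proves (i).

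Choose a basis $\{\alpha^{(u)}\}$ of $H^i(X,\V)$ with $\alpha^{(u)}\in H_{k(u)}$. Let $\{\beta^{(u)}\}$ be the dual basis of $H^{2n-i}_c(X,\V^*)$. Then $\beta^{(u)}$ annihilates $W_{w+i+k(u)-1}$. By (i) and Corollary \ref{compact},
$$
\|\alpha^{(u)}\|_R=O(R^{k(u)/2}),\qquad\|\beta^{(u)}\|_{c,R}=O(R^{-k(u)/2}).
$$
The Cauchy-Schwarz inequality gives $|\langle\alpha,\beta\rangle|\leq\|\alpha\|_R\|\beta\|_{c,R}$ for all $\alpha$ and $\beta$. For $\alpha=\sum a_u\alpha^{(u)}$ we apply it with $\beta=\beta^{(u)}$ and use the triangle inequality. This gives constants $c_1,c_2>0$ with
$$
c_1\max_u|a_u|R^{k(u)/2}\leq\|\alpha\|_R\leq c_2\sum_u|a_u|R^{k(u)/2},
$$
which is (ii). Exchanging the roles of the two bases gives
$$
\Big\|\sum b_u\beta^{(u)}\Big\|^2_{c,R}\asymp\sum|b_u|^2R^{-k(u)} .
$$
Poincar\'e duality is a duality of MHS with values in $\R(-n)$. So the basis $\{\beta^{(u)}\}$ is adapted to the weight filtration, and $\beta^{(u)}$ has weight $-w+(2n-i)-k(u)$. This is (iii) for $\V^*$, and hence for every $\V$.
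\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(i) The filtration $F$ is induced by the Hodge filtration of the complex $\Omega^*_{\bar X}(\log S)\otimes\bar\sV$. Sections of its Dolbeault resolution are pointwise bounded by a power of $\rho$, and $X$ has finite volume. So every class in $F^p$ has a representative of the stated kind.

Conversely, let $\phi$ be such a form. The complex $\Omega^*_{\bar X}(\log S)\otimes\bar\sV^*(-S)$ computes $H^*_c(X,\V^*)$. By Serre duality, the annihilator of $F^pH^i(X,\V)$ is represented by closed forms $\omega$ in the step $F^{n+1-p}$ of its Dolbeault resolution. Sections of this resolution are $O(\rho^Ne^{-\rho})$ for some $N$, so they lie in $L_t(\V^*)$ for all $t$. The form $\omega$ differs from a form with compact support by the differential of such a section. Hence $\int_X\phi\wedge\omega$ computes the Poincar\'e pairing. The integrand is a scalar form in $F^{n+1}$ and therefore zero. So the class of $\phi$ lies in $F^p$.

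(ii) Let $\phi$ be an exact $i$-form of order $\leq k$. It defines a class in $H^i(\bar X,\sW_k)$, a MHS with weights $\leq w+i+k$. The image of this class in $H^i(\bar X,\sW_{k+1})$ lies in the kernel of the map to $H^i(X,\V)$. That kernel is a quotient of $H^{i-1}(\bar X,\sM/\sW_{k+1})$, which has weights $\geq w+i+k+1$. So the image is zero. By Theorem \ref{thm2} we get $\phi=d\psi$ with $\psi\in L_{k+3/2}$. Now apply Corollary \ref{allc} to $\psi$, with $k+1$ in place of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $k\geq0$ now denote the least integer with $f\in W_{w+n+k}$. If the integral converged for some $t$ with $0\leq t<k$, Theorem \ref{thm2} would give $f\in W_{w+n+k-1}$. It remains to prove convergence for $t>k$.

Let $M$ be the $\mathcal D$-module of $\sW_k$. The morphism $H^n(\bar X,\sW_k)\to H^n(X,\V)$ is strict for $F$, and the step $F^{n+p_0}$ of the de Rham complex of $M$ is a subsheaf of $\Omega^n_{\bar X}\otimes M$. So $f$ is a section of $\Omega^n_{\bar X}\otimes M$. In a chart write
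$$
f=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_r}{z_r}\wedge dz'\otimes h,
$$
where $h$ is a holomorphic section of $\bar F^{p_0}$. In the notation of Section \ref{local}, its value at the centre lies in $V_{\{1,\ldots,r\}}\cap F^{p_0}$. This space is stable under $Y$. It injects into $H^r(A)$, because $F^{p_0}=\bigoplus_qI^{p_0,q}$ while the images of the $N_j$ lie in $\bigoplus_{p<p_0}I^{p,q}$. By Lemma \ref{bounds}, applied to $\sW_k=\sW_{k+1,\emptyset}$, the eigenvalues $e$ of $Y$ on it satisfy $2r+e\leq r+k$. So the value of $h$ at the centre lies in $W^r_{k-r}$.

We apply this at every point of every stratum and use continuity. It follows that, in any chart and for any ordering, $h$ takes values in $W^a_{k-a}$ on $\{z_1=\cdots=z_a=0\}$. Write $h=\sum h_v\tilde v$ in an adapted basis. On the sector $\{s_a\geq0\}$, the term with $v$ contributes at most a constant times
$$
|h_v|^2\exp\Big(\sum_a\big(a+e_a(v)-t\big)s_a\Big)\,d\mu
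$$
to the integral. If $e_a(v)\leq k-a$ for all $a$, every exponent is negative and the integral converges. Otherwise let $b$ be the least index with $e_b(v)>k-b$. Then $h_v$ vanishes on $\{z_1=\cdots=z_b=0\}$, so $h_v=O(e^{-2\pi y_b})$ on the sector. The exponents with $a<b$ are negative. The factors with $a\geq b$ are bounded by a power of $y_b=\exp(\sum_{a\geq b}s_a)$. So the integral converges in this case too.
\end{proof}

\begin{example}
We conclude with the varieties of \cite{MSYZ}. Let $X$ be a Hilbert modular variety of dimension $n\geq2$ and of neat level. Let $\V=\V_m$ with $m_1=\cdots=m_n>0$, so that $w=|m|=nm_1$. Let $y_1,\ldots,y_n$ now denote the imaginary parts of the coordinates on the product of upper half planes. Near a cusp we have $\rho\asymp(y_1\cdots y_n)^{1/n}$. For a holomorphic modular form $f$ of parallel weight $m_1+2$, the integral in Theorem \ref{thm4} is
$$
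\int\rho^{-t}|f(z)|^2(y_1\cdots y_n)^{m_1}\,dx\,dy .
$$
It converges for all $t$ if $f$ is a cusp form, and otherwise exactly for $t>|m|+n$. We recover the two weights $|m|+n$ and $2(|m|+n)$ found in \cite{MSYZ}.

By \cite{MSYZ}, a non-zero Eisenstein class $\alpha$ of any degree $i$ with $n\leq i\leq2n-1$ has weight $2(|m|+n)$. Theorem \ref{thm1} therefore gives
$$
\|\alpha\|_R^2\asymp R^{|m|+2n-i}
$$
for the Poincar\'e metric of every toroidal compactification as above.
\end{example}

\end{document}
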